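# Parallel search and parallel sampling need about √n rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Karp, Upfal and Wigderson showed in 1985 that a maximal independent set of an arbitrary independence system on n elements can be found in O(√n) rounds of independence queries, and that Ω̃(n^{1/3}) rounds are necessary. We close this gap. With p queries per round, for any n ≤ p ≤ 2ⁿ, the randomized round complexity is Θ(√(n/log p)). The same bound holds for the parallel reduction of search to decision on {0,1}ⁿ. We then show that sampling from a distribution on [n]ⁿ with an exact counting oracle needs Ω̃(√n) rounds. This improves the Ω̃(n^{1/3}) bound of Anari, Gao and Rubinstein and matches the best known algorithm up to logarithmic factors.

## 1. Introduction

An algorithm interacts with an oracle in rounds and submits at most p queries per round. It may be randomized, and its computation is unrestricted. We study three problems.

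* **Maximal independent set (MIS).** The input is a nonempty downward-closed family of subsets of [n], called independent sets. The oracle says whether a set is independent. The task is to find a maximal independent set.
* **Search via decision.** The input is a nonempty F ⊆ {0,1}ⁿ. The oracle says whether a partial assignment extends to a member of F. The task is to find a member of F.
* **Sampling via counting.** The input is a distribution μ on [q]ⁿ. The oracle returns the exact probability of a partial assignment. The task is to sample from μ.

Search via decision is a special case of MIS on the 2n elements [n]×{0,1}: the independent sets are the extendable partial assignments.

### Previous results

Karp, Upfal and Wigderson [KUW] solved MIS in O(√n) expected rounds and proved a lower bound of Ω((n/log(np))^{1/3}). To my knowledge, these are still the best bounds for general independence systems. Matroids admit faster algorithms, beginning with the Õ(n^{7/15}) bound of Khanna, Putterman and Song [KPS].

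Anari, Gao and Rubinstein [AGR] asked for the round complexity of sampling via counting with polynomially many queries. They proved an upper bound of Õ(n^{2/3}) and a lower bound of Ω̃(n^{1/3}). Their lower bound holds already for q = 2 and also covers search via decision. Anari et al. [A+] improved the upper bound to O(√(n log q) log³n) expected rounds, with O(qn log n) expected queries.

Both lower bounds hide a partition into blocks, and fluctuations inside the blocks limit them to the exponent 1/3. The same exponent appears in the recent bound of Kou and Wang [KW] for near-isotropic diffusion sampling with approximate scores.

### New results

Throughout, n is sufficiently large, p ≥ n, and c > 0 is a small absolute constant.

**Theorem 1.**

(a) If 1 ≤ r ≤ c√(n/log p), then every r-round algorithm for search via decision succeeds with probability at most 3/n on some input.

(b) MIS has a zero-error algorithm with O(1+√(n/log p)) expected rounds.

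By the reduction above and Markov's inequality, **both problems have randomized round complexity Θ(√(n/log p)) for n ≤ p ≤ 2ⁿ**. This improves both bounds of [KUW]. Together with [KPS], it shows that general independence systems are polynomially harder than matroids.

**Theorem 2.** Suppose that either

* q ≥ n² and 1 ≤ r ≤ c√n / log p, or
* q ≥ n and 1 ≤ r ≤ c√n / (log n · log p).

Then for every r-round algorithm with an exact counting oracle there is a distribution μ on [q]ⁿ such that the law of the output has total variation distance at least 1 − 6/n from μ.

Together with [A+], **sampling via counting has round complexity Θ̃(√n) for n ≤ q ≤ poly(n)**. The same holds for conditional-marginal queries, since each can be simulated by q+1 counting queries. The exponent for sampling over small alphabets, such as q = 2, remains open.

### The idea

Bercea, Goyal, Harris and Srinivasan [BGHS] compute a maximal independent set of an explicitly given hypergraph by *reducing its dimension through sampling*. If there are not too many edges, a random sample of the vertices contains no large edge. Each round therefore deals only with small edges, and the next round takes a new sample.

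We give this tool to the adversary and apply it to the hypergraph formed by the algorithm's *queries*. A partial assignment is a subset of [n]×[q], and a random sample of [n]×[q] contains no large query. By taking exponentially many independent samples, we can place the cutoff between small and large where we like and make its width Õ(√n). We then sample again inside each sample, with a slightly higher cutoff. There is room for Ω̃(√n) cutoffs, and each round gets past only a constant number of them.

Exact counts need a second idea, because their low-order digits depend on the entire construction. We give the samples Gaussian weights and prove that the weights on one level mask all deeper levels.

The use of increasing thresholds to release one layer per round comes from [KUW]. Our tree is related to Talagrand's random DNF [T] and its multilevel versions in monotonicity testing [CWX, C+]. Lemma 4 adapts an argument of Wigderson and Yehudayoff [WY].

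## 2. A tree of random samples

A *box* is a nonempty product u = Σ₁×…×Σₙ ⊆ [q]ⁿ. Coordinate i is *free* in u if |Σᵢ| > 1. A *query* Q is a partial assignment, which we identify with its set of extensions. Let |Q| be the number of coordinates that Q pins, and let $|Q|_u$ be the number of those that are free in u.

Given a parameter K ≥ 2, put

$$a=\Big\lceil\sqrt{2n\ln(2K^2)}\Big\rceil,\qquad D=\Big\lfloor \frac n{3a}\Big\rfloor,\qquad n_k=n-ka .$$

We will always have D ≥ 1. Note that $n_k\ge 2n/3$ for k ≤ D.

We build a random tree of depth D whose nodes are labelled by boxes. The root, at level 0, is [q]ⁿ. Each node at level k−1 has $B_k$ children, generated independently by one of two rules.

* **Binary rule (q = 2).** Choose a uniformly random set of $a$ free coordinates and fix them to independent uniform bits.
* **Large-alphabet rule (q = tn, where t ∈ {1,n}).** Independently replace each side Σᵢ by a uniformly random subset of size $tn_k$.

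Suppose that Q meets a level-(k−1) node u and $|Q|_u=s$. The probability that Q meets a given child of u depends only on k and s. Call it $\pi_k(s)$. Under both rules,

$$\pi_k(s+1)\le e^{-a/(2n)}\pi_k(s),\qquad\text{and}\qquad \pi_k(s)\ge 2^{-a}\ \text{ for } s\le n/3. \tag{1}$$

For the large-alphabet rule, $\pi_k(s)=(n_k/n_{k-1})^s$. So (1) follows from $e^{-3a/(2n)}\le n_k/n_{k-1}\le e^{-a/n}$.

For the binary rule, $\pi_k(s)=\mathbb E\,2^{-H}\ge2^{-a}$, where H counts the chosen coordinates among the s pinned ones. Moreover,

$$\pi_k(s)-\pi_k(s+1)=\frac12\,\mathbb E\Big[2^{-H}\,\frac{a-H}{n_{k-1}-s}\Big]\ge \frac12\,\pi_k(s)\,\frac a{n_{k-1}},$$

because two decreasing functions of H are nonnegatively correlated. This proves (1).

Set $B_k=\lceil K/\pi_k((k-1)a)\rceil$. By (1) and the choice of a,

$$B_k\pi_k(s)\ge K\ \text{ for } s\le (k-1)a,\qquad B_k\pi_k(s)\le 1/K\ \text{ for } s\ge ka. \tag{2}$$

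Also $2\le B_k\le 2K2^a\le e^{2a}$, so the tree has at most $2e^{2n/3}\le e^n$ nodes.

Let $L_k$ be the set of level-k nodes and let $N_k=|L_k|$. Let $T_k$ denote the tree down to level k. Let F be the union of the leaf boxes.

Call Q *heavy* at $v\in L_k$ if Q meets v and $|Q|_v>ka$. Let $Z_k(Q)$ be the number of level-k nodes at which Q is heavy. Call Q **k-safe** if $Z_k(Q)=0$.

If Q is heavy at a node, then it is heavy at the parent. This has two consequences.

* A k-safe query is also (k+1)-safe.
* A point of F, viewed as a query, is not k-safe for any k ≤ D. Indeed, it is heavy at any leaf containing it, because a leaf has at least 2n/3 > Da free coordinates.

**Lemma 3.** Let $\mathcal S_k$ be the event, determined by $T_k$, that $Z_k(Q)\le n^2$ for every query Q.

(a) With probability at least 1 − 1/n, all of $\mathcal S_0,\dots,\mathcal S_D$ hold.

(b) If $T_{k-1}$ satisfies $\mathcal S_{k-1}$, then $\Pr[Q\text{ is not }k\text{-safe}\mid T_{k-1}]\le n^2/K$ for every Q.

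*Proof.* If Q is heavy at $v\in L_k$, then Q is heavy at the parent u and $|Q|_u>ka$. Given $T_{k-1}$, the variable $Z_k(Q)$ is therefore a sum of independent indicators whose total mean is at most $Z_{k-1}(Q)/K$, by (2). This proves (b). It also gives

$$\mathbb E\big[2^{Z_k(Q)}\mid T_{k-1}\big]\le e^{Z_{k-1}(Q)/K}\le 2^{Z_{k-1}(Q)}.$$

Hence $\mathbb E\,2^{Z_k(Q)}\le2$ and $\Pr[Z_k(Q)>n^2]\le 2^{1-n^2}$. A union bound over k and over the at most $(n^2+1)^n$ queries proves (a). ∎

## 3. Proof of Theorem 1(a)

Use the binary rule with K = p⁵, and take F as the input. For small c we have r+1 ≤ D. By averaging, it suffices to bound the success probability of a deterministic algorithm on this random input.

Let $\mathcal C$ be the following event: whenever 1 ≤ k ≤ D and a query Q meets a node $u\in L_{k-1}$ with $|Q|_u\le(k-1)a$, the query also meets a child of u. By (2), this fails for a given node and query with probability at most $e^{-K}$. So

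$$\Pr[\mathcal C\text{ fails}]\le e^n3^ne^{-K}\le 1/n.$$

Suppose that $\mathcal C$ holds and that a k-safe query Q meets $v\in L_k$. Then $|Q|_v\le ka$, and repeated use of $\mathcal C$ shows that Q meets a leaf. Thus, on $\mathcal C$,

$$\text{a }k\text{-safe query meets }F\text{ if and only if it meets a node of }L_k. \tag{3}$$

Consider a *simulated run*, in which a query in round k is answered "yes" exactly when it meets a node of $L_k$. Treat the output as the only query of round r+1.

In this run, the queries of round k are determined by $T_{k-1}$. By Lemma 3, the probability that some round k ≤ r+1 contains a query that is not k-safe is at most

$$1/n+(r+1)\,p\,n^2/K\le 2/n.$$

If there is no such query and $\mathcal C$ holds, then (3) and induction on the rounds show that the real run equals the simulated run. Its output is (r+1)-safe, so it is not in F. The success probability is therefore at most 3/n. ∎

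## 4. Proof of Theorem 1(b)

We refine the random-prefix algorithm of [KUW] by taking the best of a random number of orderings.

Maintain an independent set I and a set R of candidates, starting from I = ∅ and R = [n]. An element e is *blocked* by an independent set J if J∪{e} is dependent. We maintain that I blocks every element outside I∪R.

Let ℓ = ⌊(log₂p)/4⌋ and w = |R|. If w < ℓ, query I∪S for every S ⊆ R and output a maximal independent one. Otherwise put k = ⌈√(wℓ)⌉, so that ℓ ≤ k ≤ w and k ≤ 2√(wℓ), and run the following two-round phase.

1. Choose i uniformly from {0,…,ℓ−1} and draw $2^i$ independent uniform orderings of R. For each ordering, query I together with each prefix of length at most k. Let τ be the largest length for which the answer is "independent". The *winner* is the first ordering with the largest τ. Move its first τ elements from R to I.
2. Query I∪{e} for every e ∈ R, and remove the blocked elements from R.

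Step 1 uses at most $2^{\ell-1}k\le p^{1/4}\sqrt{n\ell}\le p$ queries, and step 2 uses at most n. Blocked elements stay blocked as I grows, so the output is always maximal.

Put ε = ℓ/(12k) ≤ 1/12. Call an ordering *bad* if τ < k and I together with its first τ elements blocks fewer than ε(w−τ) of the other candidates. For a single random ordering, let $x_j=\Pr[\tau\ge j]$. Given the first j elements, the next one is uniform among the rest. Hence

$$\Pr[\tau=j\text{ and the ordering is bad}]\le\varepsilon x_j .$$

We claim that the winner is bad with probability at most 1/2. Split the values j < k with $x_j>0$ into two classes.

*Values with $x_{j+1}<x_j/2$.* Here Pr[bad | τ = j] ≤ 2ε. Given the τ-values of all the orderings, the winner is distributed as a single ordering conditioned on its τ-value. So these values contribute at most 2ε in total.

*Values with $x:=x_{j+1}\ge x_j/2$.* For the winner to be bad with τ = j, some ordering must have this property while all others have τ ≤ j. This has probability at most

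$$\frac1\ell\sum_{i\ge0}2^i\cdot2\varepsilon x\,(1-x)^{2^i-1}\le\frac{4\varepsilon}\ell\sum_{s\ge1}x(1-x)^{s-1}=\frac{4\varepsilon}{\ell}.$$

The inequality compares term i with the terms $2^{i-1}<s\le2^i$.

The total is at most 2ε + 4εk/ℓ ≤ 1/2, as claimed.

If the winner is not bad, then R loses either at least k elements or at least τ + ε(w−τ) ≥ εw elements. Both numbers are at least √(wℓ)/24. So each phase decreases √|R| by at least √ℓ/96 in conditional expectation. The expected number of phases is therefore at most 96√(n/ℓ). ∎

## 5. Proof of Theorem 2

### 5.1 Two general lemmas

The first lemma limits cancellation in a sum of few product vectors. Its bound does not depend on n.

**Lemma 4.** For each i ∈ [n], let $(e_{i,y})_y$ be a finite family of unit vectors in a real Hilbert space. Suppose that C ≥ 1 and that $|\alpha_y|\le C\|\sum_{y'}\alpha_{y'}e_{i,y'}\|$ for all i, α and y. Let

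$$\Psi=\sum_{x\in X}\gamma_x\,e_{1,x_1}\otimes\dots\otimes e_{n,x_n},$$

where X is a set of at most M strings. Then $|\gamma_x|\le (CM)^{\log_2|X|}\,\|\Psi\|$ for every x ∈ X.

*Proof.* Fix M and use induction on |X|. The case |X| = 1 is clear, so let |X| ≥ 2.

The map $\sum_{y'}\alpha_{y'}e_{i,y'}\mapsto\alpha_ye_{i,y}$ has norm at most C, and so does its tensor product with the identity. Thus the part of Ψ consisting of the terms with $x_i=y$ has norm at most C‖Ψ‖.

Let $x^*_i$ be a most frequent i-th symbol in X. Every x ∈ X other than $x^*$ has a coordinate i with $x_i\ne x_i^*$. At most |X|/2 strings of X have the symbol $x_i$ in position i. Applying the induction hypothesis to their terms gives

$$|\gamma_x|\le b\|\Psi\|,\qquad\text{where } b=C(CM)^{\log_2|X|-1}\ge1.$$

If $x^*\in X$, the triangle inequality gives $|\gamma_{x^*}|\le(1+(|X|-1)b)\|\Psi\|\le Mb\|\Psi\|$. Since $Mb=(CM)^{\log_2|X|}$, the induction is complete. ∎

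The second lemma says that Gaussian noise hides a smaller random signal, even from adaptive queries with exact answers.

**Lemma 5.** Let $\mathcal A$ be a finite subset of a real vector space V, and let $b:V\to\mathbb R^N$ be linear. Let g be a standard Gaussian vector in $\mathbb R^N$. Let Y be independent of g, and let h be a linear functional on V determined by Y. Suppose that

$$\mathbb E\,h(f)^2\le\eta^2\|b(f)\|^2$$

whenever f is a linear combination of at most m elements of $\mathcal A$.

A deterministic procedure adaptively queries at most m elements of $\mathcal A$. Let $P_0$ be the joint law of Y and the transcript when the answer to f is ⟨g,b(f)⟩. Let $P_1$ be the joint law when the answer is ⟨g,b(f)⟩ + h(f). Then $d_{TV}(P_0,P_1)\le\eta\sqrt m$.

*Proof.* Let $f_j$ be the j-th query. Using a fixed rule, subtract a linear combination of the earlier queries to obtain $f'_j$ with $b(f'_j)$ orthogonal to $b(f_1),\dots,b(f_{j-1})$. Only finitely many vectors f′ can arise in this way. So, almost surely, h(f′) = 0 for all those with b(f′) = 0.

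Condition on Y and the first j−1 answers. The component of g orthogonal to $b(f_1),\dots,b(f_{j-1})$ is still standard Gaussian. Hence the j-th answer, minus the corresponding combination of earlier answers, has law $N(0,\|b(f_j')\|^2)$ under $P_0$ and law $N(h(f'_j),\|b(f_j')\|^2)$ under $P_1$.

The chain rule for relative entropy, with 0/0 = 0, gives

$$\mathrm{KL}(P_0\|P_1)=\sum_j\mathbb E_{P_0}\frac{h(f_j')^2}{2\|b(f_j')\|^2}\le\frac{m\eta^2}2 .$$

The inequality holds because $f_j'$ is independent of Y under $P_0$. Pinsker's inequality finishes the proof. ∎

### 5.2 The hard distribution

Extra symbols can be left unused, so we may assume q = tn with t ∈ {1,n}. Define

$$m=np,\qquad d=\Big\lfloor\frac{\ln(5m)}{\ln(1+t)}\Big\rfloor,\qquad M=mq^d,$$

$$\Lambda=M(n^3M)^{2\log_2M},\qquad \eta=\frac1{2M\Lambda},\qquad K=\eta^{-4}.$$

Then $\eta\le m^{-10}$ and ln K = O(log²M). If t = n, then M ≤ 25m³, so log M = O(log p). If t = 1, then log M = O(log n · log p). In both cases, the hypothesis of Theorem 2 gives 2r+1 ≤ D for small c.

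Build the tree with the large-alphabet rule. All coordinates are always free, so Q is k-safe exactly when |Q| ≤ ka or Q meets no node of $L_k$.

Let $U_v$ be the uniform distribution on the box v. Give every node an independent standard Gaussian $g_v$, and define the signed measures

$$\nu_k=\frac1{N_k}\sum_{v\in L_k}U_v,\qquad \xi_k=\frac1{N_k}\sum_{v\in L_k}g_vU_v,\qquad \omega=n^3\nu_D+\sum_{k=0}^D(n\nu_k+\xi_k).$$

With probability at least $1-2e^{n-n^2/2}\ge 3/4$, all the weights satisfy $|g_v|<n$. Call such an outcome *valid*. In a valid outcome ω is a positive measure, and we let μ be its normalization. Then

$$\mu(F)\ge\frac{n^3}{n^3+2n(D+1)}\ge1-\frac2n. \tag{4}$$

For a signed measure λ and a function f on [q]ⁿ, write λ(f) for the integral of f. Given the tree, $\xi_k(f)$ is a centered Gaussian with variance

$$\sigma_k(f)^2=\frac1{N_k^2}\sum_{v\in L_k}U_v(f)^2.$$

### 5.3 One level masks all deeper levels

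An algorithm can combine exact answers with arbitrary coefficients in an attempt to cancel the noise $\xi_k$. The next lemma shows that doing so also cancels the deeper levels.

**Lemma 6.** For each 1 ≤ k < D there is an event $\mathcal G_k$, determined by $T_k$ and of probability at least $1-n^{-2}$, on which the following holds. If f is a linear combination of at most m indicators of (k−1)-safe queries and k < l ≤ D, then

$$\mathbb E[\sigma_l(f)^2\mid T_k]\le 4M\Lambda\,K^{-(l-k)}\,\sigma_k(f)^2 .$$

*Proof.* Put $\rho=n_k/n_{k-1}$. Call Q *small in* $u\in L_{k-1}$ if Q meets u and |Q| ≤ (k−1)a. For such Q and a child v of u, put

$$\varphi_Q(v)=\rho^{-|Q|/2}\,\mathbf 1[Q\text{ meets }v].$$

Write $\mathbb E_u$ for expectation over a fresh random child of u, and $\sum_v$ for the sum over its $B_k$ actual children. Then $\mathbb E_u\varphi_Q^2=1$, and $\varphi_Q^2\le B_k/K$ by (2).

**Step 1: the event.** Let $\mathcal G_k$ be the event that, for all $u\in L_{k-1}$ and all Q, Q′ small in u,

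$$\Big|\frac1{B_k}\sum_v\varphi_Q(v)\varphi_{Q'}(v)-\mathbb E_u[\varphi_Q\varphi_{Q'}]\Big|\le\eta. \tag{5}$$

Given $T_{k-1}$, the summands are independent, lie in $[0,B_k/K]$, and have mean at most 1. Their variance is therefore at most $B_k/K$. By Bernstein's inequality, (5) fails with probability at most $2e^{-K\eta^2/3}=2e^{-1/(3\eta^2)}$. A union bound over the at most $e^n(n^2+1)^{2n}$ triples (u,Q,Q′) gives $\Pr[\mathcal G_k]\ge1-n^{-2}$.

Now fix $T_k$ satisfying $\mathcal G_k$, a function f as in the statement, and a node $u=\Sigma_1\times\dots\times\Sigma_n$ in $L_{k-1}$.

**Step 2: removing linear dependencies.** The queries in f that do not meet u vanish on u. The others are small in u, because they are (k−1)-safe.

Choose z ∈ u uniformly, and let A(Q) be the number of coordinates i that Q pins to $z_i$. Since $|\Sigma_i|=tn_{k-1}$,

$$\mathbb E\,(1+t)^{A(Q)}\le(1+1/n_{k-1})^n\le e^{3/2}<5.$$

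Summing over the queries in f shows that some z has $(1+t)^{A(Q)}\le5m$ for all of them. Fix this z. Then A(Q) ≤ d for all of them.

On u we can substitute

$$\mathbf 1[x_i=z_i]=1-\sum_{y\in\Sigma_i\setminus\{z_i\}}\mathbf 1[x_i=y].$$

Each query expands into at most $q^d$ terms. After collecting equal terms,

$$f=\sum_{R\in\mathcal R}\beta_R\mathbf 1_R\quad\text{on }u,$$

where $\mathcal R$ is a set of at most M queries. Each is small in u, and none pins any coordinate i to $z_i$.

**Step 3: little cancellation on level k.** For a child v of u,

$$\beta_RU_v(R)=\gamma_R\varphi_R(v),\qquad\text{where }\gamma_R=\beta_R(tn_k)^{-|R|}\rho^{|R|/2}.$$

The sides $\Sigma_i'$ of a random child are independent. So $\varphi_R$ is a tensor product of unit vectors in the $L^2$ spaces of these sides. Its i-th factor is $e_{i,*}=1$ if R does not pin i, and is $e_{i,y}=\rho^{-1/2}\mathbf 1[y\in\Sigma_i']$ if R pins i to $y\in\Sigma_i\setminus\{z_i\}$.

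We check the hypothesis of Lemma 4 with C = n³. Let $\psi=\alpha_*+\sum_{y\ne z_i}\alpha_ye_{i,y}$. Put $\alpha_{z_i}=0$, and let $\bar\alpha$ be the mean of $\alpha_y$ over $y\in\Sigma_i$. The variance formula for sampling without replacement gives, for every $y\in\Sigma_i\setminus\{z_i\}$,

$$\|\psi\|^2\ge\operatorname{Var}\psi=(1-\rho)\frac{|\Sigma_i|}{|\Sigma_i|-1}\sum_{y'\in\Sigma_i}(\alpha_{y'}-\bar\alpha)^2\ge\frac{\alpha_y^2}{2n}.$$

The last step uses 1−ρ ≥ 1/n and keeps only the terms y′ = y and $y'=z_i$. Thus $|\alpha_y|\le\sqrt{2n}\,\|\psi\|$. The triangle inequality then gives $|\alpha_*|\le q\sqrt{2n}\,\|\psi\|\le n^3\|\psi\|$, as required.

Lemma 4 now yields $\mathbb E_u[(\sum_R\gamma_R\varphi_R)^2]\ge\|\gamma\|_2^2/\Lambda$. By (5) and $\|\gamma\|_1^2\le M\|\gamma\|_2^2$,

$$\frac1{B_k}\sum_vU_v(f)^2\ge\Big(\frac1\Lambda-M\eta\Big)\|\gamma\|_2^2=\frac{\|\gamma\|_2^2}{2\Lambda}.$$

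Inequality (5) also gives $\sum_v\varphi_R(v)^2\le2B_k$. Therefore

$$\sum_R\beta_R^2\sum_vU_v(R)^2\le 2B_k\|\gamma\|_2^2\le4\Lambda\sum_vU_v(f)^2. \tag{6}$$

**Step 4: decay on deeper levels.** Let $R\in\mathcal R$ and j > k. If w′ is a random child of $w\in L_{j-1}$, then by (2),

$$\mathbb E\,U_{w'}(R)^2=\frac{U_w(R)^2}{\pi_j(|R|)}\le\frac{B_j}K\,U_w(R)^2 .$$

Sum over the $B_j$ children, use $N_j=B_jN_{j-1}$, and iterate over j. This gives

$$\mathbb E\Big[\frac1{N_l^2}\sum_{w\in L_l\text{ below }u}U_w(R)^2\ \Big|\ T_k\Big]\le\frac{K^{-(l-k)}}{N_k^2}\sum_vU_v(R)^2 .$$

For w below u, Cauchy–Schwarz gives $U_w(f)^2\le M\sum_R\beta_R^2U_w(R)^2$. Combining these two bounds with (6), and summing over $u\in L_{k-1}$, proves the lemma. ∎

We now split ω at level k:

$$\omega=\kappa_k+\xi_k+h_k,\qquad h_k=\sum_{l>k}\big(c_l(\nu_l-\nu_{l-1})+\xi_l\big),$$

where $c_l=n^3+n(D-l+1)\le2n^3$. The remaining term is

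$$\kappa_k=n^3\nu_k+n\sum_{j=0}^D\nu_{\min(j,k)}+\sum_{j<k}\xi_j .$$

It is determined by $T_k$ and the weights on levels 0,…,k−1.

By symmetry, the expectation of $U_v$ over a random child v of u is $U_u$. So the numbers $(\nu_l-\nu_{l-1})(f)$ are martingale differences. Since children are independent, their conditional variances are at most $\mathbb E[\sigma_l(f)^2\mid T_{l-1}]$. Given the whole tree, the numbers $\xi_l(f)$ are independent and centered.

All summands of $h_k(f)$ are therefore orthogonal given $T_k$. On $\mathcal G_k$, for f as in Lemma 6, we obtain

$$\mathbb E[h_k(f)^2\mid T_k]\le5n^6\sum_{l>k}\mathbb E[\sigma_l(f)^2\mid T_k]\le\frac{40n^6M\Lambda}K\,\sigma_k(f)^2\le\eta^2\sigma_k(f)^2. \tag{7}$$

### 5.4 Each round gains at most two levels

Fix the algorithm's random coins. We answer each query Q with ω(Q), and we add the empty partial assignment to the first round. In a valid outcome, the algorithm can then compute μ(Q) by division.

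Extend the algorithm to all other real answer sequences, measurably and within its query budget. This lets us analyze it without conditioning on validity. It makes at most rp+1 ≤ m queries. As before, treat its output as the only query of round r+1.

Let $E_j$ be the event that all queries in rounds 1,…,j are (2j−1)-safe. The empty assignment is always safe, so Lemma 3(b) gives $\Pr[E_1\text{ fails}]\le pn^2/K\le n^{-2}$.

**Claim.** For 1 ≤ j ≤ r and k = 2j,

$$\Pr\big[(E_j\setminus E_{j+1})\cap\mathcal S_k\cap\mathcal G_k\big]\le n^{-2}.$$

*Proof.* Condition on a tree $T_k$ satisfying $\mathcal S_k\cap\mathcal G_k$, and on the weights on levels 0,…,k−1. This fixes $\kappa_k$ and the set of (k−1)-safe queries. Apply Lemma 5 with the following choices.

* $\mathcal A$ is the set of indicators of (k−1)-safe queries.
* $g=(g_v)_{v\in L_k}$ and $b(f)=(U_v(f)/N_k)_{v\in L_k}$. Thus $\langle g,b(f)\rangle=\xi_k(f)$ and $\|b(f)\|=\sigma_k(f)$.
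* Y consists of all boxes and weights on levels greater than k, and $h=h_k$.
* The procedure runs the first j rounds of the algorithm, adding $\kappa_k(Q)$ to each answer. It aborts before asking any query that is not (k−1)-safe.

The hypothesis of Lemma 5 is (7), and $P_1$ describes the real run up to the abort.

Let $\mathcal B$ be the event that the procedure does not abort and that some query chosen for round j+1 is not (k+1)-safe. This event is determined by Y and the transcript. In the real run it equals $E_j\setminus E_{j+1}$, because the earlier queries remain safe.

Under $P_0$, the queries chosen for round j+1 are independent of Y. So Lemma 3(b) gives $P_0(\mathcal B)\le pn^2/K$. By Lemma 5,

$$P_1(\mathcal B)\le pn^2/K+\eta\sqrt m\le n^{-2}. \qquad ∎$$

Summing over j, and using Lemma 3(a) and Lemma 6,

$$\Pr[E_{r+1}\text{ fails}]\le\frac1n+\frac r{n^2}+\frac{r+1}{n^2}\le\frac3n .$$

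On $E_{r+1}$ the output is (2r+1)-safe, and 2r+1 ≤ D, so the output is not in F.

Now average over the algorithm's coins and condition on validity, which has probability at least 3/4. There is a valid outcome for which the output lies in F with probability at most 4/n. By (4), the corresponding distribution μ gives F mass at least 1 − 2/n. The total variation distance is therefore at least 1 − 6/n. This proves Theorem 2. ∎
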